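\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\hh{\mathfrak h}
\newcommand\hk{\mathfrak k}
\newcommand\hl{\mathfrak l}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cO{\mathcal O}
\newcommand\cT{\mathcal T}
\newcommand\Z{\mathbf Z}
\newcommand\one{\mathbf 1}
\newcommand\Sym{\operatorname{Sym}}

\title[Uniform exponential growth for cube complexes]{Uniform exponential growth
for CAT(0) cube complexes of every dimension}
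\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite set of automorphisms of a CAT(0) cube complex of dimension
at most $d$, where $d\ge2$. We prove that either two words of length at most
$10d^3$ in $F$ freely generate a free semigroup, or $\langle F\rangle$
stabilizes a flat. The elements of $F$ need not be hyperbolic. Consequently, a
finitely generated group acting with finite stabilizers on such a complex is
virtually abelian or has growth rate at least $2^{1/(10d^3)}$. This confirms an
expectation of Kar and Sageev, who treated free actions on square complexes.
When the stabilizers have order at most $B$, we obtain a free subgroup in place
of the free semigroup, with generators of length $O(d^6(d^3+\log B))$. Examples
show that the dependence on $d$ cannot be removed and that the dependence on
$B$ has the right order.
\end{abstract}

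\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set $F$. Words in $F$ may involve
inverses, and $|g|$ denotes the word length of $g$. Put
\[
\omega(G,F)=\lim_{n\to\infty}\#\{g:|g|\le n\}^{1/n},
\qquad \omega(G)=\inf_F\,\omega(G,F).
\]
One says that $G$ has \emph{uniform exponential growth} when $\omega(G)>1$.
Answering a question of Gromov, Wilson \cite{Wilson} showed that exponential
growth need not be uniform, and Sauer and Schesler \cite{SS} have recently shown
that Thompson's group $V$ is a finitely presented example. The group $V$ acts
properly on an infinite-dimensional CAT(0) cube complex. This paper is about
the finite-dimensional case.

The usual route to a lower bound is the following remark: if two elements of
length at most $L$ freely generate a free semigroup, then
$\omega(G,F)\ge2^{1/L}$. Kar and Sageev \cite{KS} proved that a finite set of
hyperbolic automorphisms of a CAT(0) square complex either yields such a pair
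with $L=10$ or stabilizes a flat. They expected that, for free actions in any
dimension, there would be a lower bound on growth depending only on the
dimension. Gupta, Jankiewicz and Ng \cite{GJN} allowed elliptic generators in
dimension two, with the bound $2^{1/600}$. They also treated free actions on
cocompact complexes of any dimension with isolated flats, building on work of
Jankiewicz \cite{J}. Other results in higher dimensions assume a hierarchically
hyperbolic structure or a factor system \cite{ANS,Z}. For general cubulated
groups, the problem of finding uniformly short free semigroups or free groups
is posed by Hagen in \cite[Section 6]{Hagen}.

We settle the problem in all dimensions. Throughout, $d\ge2$ is an integer and
actions are by cubical automorphisms. Complexes need not be locally finite. A
\emph{flat} is a convex subset isometric to a Euclidean space, possibly a
point.

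\begin{theorem}\label{Main}
Let $G=\langle F\rangle$, with $F$ finite, act on a CAT(0) cube complex $X$ of
dimension at most $d$. Then either
\begin{enumerate}
\item two words of length at most $10d^3$ in $F$ freely generate a free
semigroup, or
\item $G$ stabilizes a flat in $X$, and has a normal subgroup $N$ such that
$N$ fixes a point and $G/N$ is virtually abelian.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Growth}
Let $G$ be a finitely generated group acting with finite point stabilizers on a
CAT(0) cube complex of dimension at most $d$. Then $G$ is virtually abelian or
$\omega(G)\ge2^{1/(10d^3)}$.
\end{corollary}

One step of the proof shows that if $G$ fixes no point, then some word of
length at most $2d$ is hyperbolic (Proposition \ref{Short}). A bound depending
only on the dimension was obtained in dimensions two and three in \cite{GJN},
and was left open there in higher dimensions.

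Free semigroups cannot be replaced by free groups in Theorem \ref{Main}, even
for trees. They can be once the stabilizers have bounded order, and this gives
a uniform version of the Tits alternative of Sageev and Wise \cite{SW} for
finitely generated groups.

\begin{theorem}\label{Tits}
There is an absolute constant $C$ with the following property. Let
$G=\langle F\rangle$, with $F$ finite, act on a CAT(0) cube complex of dimension
at most $d$, with all point stabilizers of order at most $B$. Then either $G$
is virtually abelian, or two words of length at most $Cd^6(d^3+\log B)$ in $F$
freely generate a free group.
\end{theorem}

This applies to every finitely generated group acting freely on a
finite-dimensional CAT(0) cube complex, and to every finitely generated
subgroup of a cocompactly cubulated group.

The examples in Section \ref{Examples} show that the term $\log B$ is optimal
up to a factor depending on $d$, and that no bound in Corollary \ref{Growth}
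can be independent of the dimension, even for free actions. They also show that
the best word length in Theorem \ref{Main} is at least $d+1$. We have not
closed the gap between $d+1$ and $10d^3$. For hyperbolic generators in
dimension two, the constant $10$ of \cite{KS} remains better than ours.

Ping-pong triples and the ``all or nothing'' principle come from \cite{KS}.
Ramsey's theorem is used there and, in higher dimensions, in \cite{J}. We also
borrow from \cite{CS} the idea of composing flips of halfspaces, and from
Caprace's appendix to \cite{CFI} the transfer characters. The new ingredient is
a local-to-global argument in the Schreier graph of an orbit of halfspaces. In
the absence of short free semigroups, we show that some ball of radius $2d$ in
this graph contains no antichain of more than $2d$ halfspaces, and that this
property passes from each ball to the adjacent ones.

\section{Halfspaces and group elements}

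From now on $X$ is a CAT(0) cube complex of dimension at most $d$, and
$G=\langle F\rangle$ acts on $X$, with $F$ finite. We regard a halfspace $\hh$
as a set of vertices, with complement $\hh^*$ and indicator function
$\one_\hh$. After one cubical subdivision there are no inversions, that is,
$g\hh\ne\hh^*$ for all $g$ and $\hh$.

Two halfspaces are \emph{comparable} if one contains the other, and
\emph{co-disjoint} if their complements are disjoint. They are
\emph{transverse} if they are not comparable, disjoint or co-disjoint. An
\emph{antichain} is a set of pairwise incomparable halfspaces, and the
\emph{width} of a set of halfspaces is the supremum of the sizes of its
antichains.

We use the following standard facts; see \cite{Sageev}. A family of pairwise
transverse halfspaces has at most $d$ members. The combinatorial distance
between two vertices is the number of hyperplanes separating them, and this
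metric is quasi-isometric to the CAT(0) metric. If $\hh$ is minimal among the
halfspaces containing a vertex $x$, then some vertex is separated from $x$ by
the hyperplane of $\hh$ and by no other. Finally, $X$ is complete, so a group
with a bounded orbit fixes a point \cite[II.2.8]{BH}, and every automorphism of
$X$ is elliptic or hyperbolic \cite{Bridson}.

\begin{definition}
Let $g\in G$. A halfspace $\hk$ is \emph{attracting}, \emph{repelling} or
\emph{periodic} for $g$ if, for some $j\ge1$, we have respectively
$g^j\hk\subsetneq\hk$, $g^j\hk\supsetneq\hk$ or $g^j\hk=\hk$. Otherwise the
halfspaces $g^i\hk$, $i\in\Z$, form an infinite antichain, and $\hk$ is
\emph{wandering} for $g$. We call this the \emph{type} of $\hk$ for $g$.
\end{definition}

Replacing $\hk$ by $\hk^*$, or $g$ by $g^{-1}$, exchanges the attracting and
repelling types. The type of $u\hk$ for $ugu^{-1}$ is the type of $\hk$ for
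$g$. We fix the notation $r=d(d+3)/2$.

\begin{lemma}\label{Types}
Let $g\in G$ and let $x$ be a vertex.
\begin{enumerate}
\item If $\hk$ is attracting for $g$, then $g^nx\in\hk$ and $g^{-n}x\notin\hk$
for all large $n$. In particular, the four types are mutually exclusive.
\item The set of attracting halfspaces for $g$ has width at most $d$. Each of
them satisfies $g^j\hk\subsetneq\hk$ for some $1\le j\le d$.
\item Two comparable halfspaces, neither of them wandering for $g$, have the
same type for $g$.
\item If $\hk$ is wandering for $g$, then three of $\hk,g\hk,\dots,g^r\hk$ are
pairwise disjoint or pairwise co-disjoint.
\item The sum of $\one_\hl(gx)-\one_\hl(x)$, as $\hl$ ranges over the
$\langle g\rangle$-orbit of $\hk$, is $1$, $-1$ or $0$ when $\hk$ is
respectively attracting, repelling or periodic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $g^j\hk\subsetneq\hk$. The halfspaces $g^{jn}\hk$, $n\in\Z$, are
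strictly decreasing. Since only finitely many hyperplanes separate two
vertices, each vertex lies in $g^{-jn}\hk$ and outside $g^{jn}\hk$ for all
large $n$. Apply this to $x,gx,\dots,g^{j-1}x$.

(2) By (1), two attracting halfspaces are neither disjoint nor co-disjoint, so
the members of an antichain of them are pairwise transverse. In particular two
of $\hk,g\hk,\dots,g^d\hk$ are comparable, and the second claim follows because
the types are exclusive.

(3) By symmetry it suffices to treat the case where one of them, $\hk$, is
attracting. Let $\hl$ be the other. If $\hl\subset\hk$, choose $z\in\hl$; then
$g^{-n}z\notin\hl$ for all large $n$. If $\hl\supset\hk$, choose $z\notin\hl$;
then $g^nz\in\hl$ for all large $n$. In both cases $\hl$ is neither periodic
nor repelling.

(4) The orbit of $\hk$ cannot contain both a disjoint pair and a co-disjoint
pair. Otherwise $g^i\hk\subset\hk^*$ and $g^j\hk^*\subset\hk$ for some
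$i,j>0$, and so $g^{i+j}\hk\subset\hk$. Now use the Ramsey bound
$R(3,d+1)\le\binom{d+2}{2}=r+1$.

(5) The term for $\hl=g^{-i}\hk$ is $\one_\hk(g^{i+1}x)-\one_\hk(g^ix)$, so the
sum telescopes. Apply (1).
\end{proof}

\section{The essential halfspaces of an action}

A halfspace, or its hyperplane, is \emph{essential} if the halfspace is
attracting for some element of $G$. The set $\cE$ of essential halfspaces is
invariant under $G$ and under complementation. The \emph{Schreier graph} of an
orbit $\cO$ of halfspaces has vertex set $\cO$, with $\hk$ joined to $s\hk$ for
each $s\in F$. It is connected and locally finite, and its balls are the sets
\[
\cB(\hk,R)=\{g\hk:|g|\le R\}.
\]

\begin{proposition}[Short hyperbolic elements]\label{Short}
Fix a vertex $x$.
\begin{enumerate}
\item Every orbit in $\cE$ contains a halfspace $\hh$ such that
$a\hh\subsetneq\hh$ for some $a$ with $|a|\le2d$.
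\item There are finitely many orbits in $\cE$, and the number of inessential
hyperplanes separating $x$ from $gx$ is bounded independently of $g\in G$.
\end{enumerate}
In particular, either $G$ fixes a point, or some element of length at most $2d$
has an attracting halfspace and is therefore hyperbolic.
\end{proposition}

\begin{proof}
Let $\cO$ be any orbit of halfspaces and put $\cA=\{\hk\in\cO:x\in\hk\}$. We
show that the conclusion of (1) holds for $\cO$ whenever $\cA$ and
$\cO\setminus\cA$ are both infinite. By Lemma \ref{Types}(1), this covers every
essential orbit.

If exactly one of $\hk$ and $s\hk$ lies in $\cA$, then $\hk$ separates $x$ from
$s^{-1}x$. So only finitely many edges of the Schreier graph join $\cA$ to its
complement. Deleting them leaves finitely many components, and hence each of
$\cA$ and $\cO\setminus\cA$ contains a ray. Joining the two rays by a shortest
path and discarding initial segments, we obtain a simple path
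$(\hk_i)_{i\in\Z}$ with $x\in\hk_{-i}$ and $x\notin\hk_i$ for all large $i$.

Each window $W_n=\{\hk_n,\dots,\hk_{n+d}\}$ contains a pair that is not
transverse. If some window contains a comparable pair, we are done with
$|a|\le d$. Otherwise every window contains a disjoint or a co-disjoint pair.
There is no disjoint pair in $W_n$ for $n\ll0$, and no co-disjoint pair for
$n\gg0$. After reindexing, $W_0$ contains a co-disjoint pair $\hk_i,\hk_j$ with
$i<j$, and $W_1$ contains a disjoint pair $\hk_{i'},\hk_{j'}$ with $i'<j'$.
Then $|i-i'|\le d$ and $|j-j'|\le d$, so there are $u,v$ of length at most $d$
with $u\hk_i=\hk_{i'}$ and $v\hk_{j'}=\hk_j$. Therefore
\[
vu\,\hk_i=v\hk_{i'}\subsetneq v\hk_{j'}^*=\hk_j^*\subset\hk_i,
\]
where the first inclusion is strict because there are no inversions. This
proves (1).

A hyperplane separating $x$ from some $gx$ is a translate of one separating $x$
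from some $sx$ with $s\in F$. Such hyperplanes therefore form finitely many
orbits, and by Lemma \ref{Types}(1) they include all essential hyperplanes. By
what we have just proved, each inessential orbit can be oriented so that the
corresponding set $\cA$ is finite. At most $|\cA\cup g\cA|\le2|\cA|$ of its
hyperplanes then separate $x$ from $gx$. This proves (2). If $\cE$ is empty, it
follows that $Gx$ is bounded.
\end{proof}

The next proposition is the source of the flat in Theorem \ref{Main}.

\begin{proposition}\label{Flat}
If $\cE$ has finite width, then conclusion (2) of Theorem \ref{Main} holds.
\end{proposition}

\begin{proof}
No essential halfspace is wandering for any element of $G$, since its orbit
would be an infinite antichain in $\cE$. Let $\Omega$ be the set of classes of
the equivalence relation on $\cE$ generated by comparability. It is finite,
because a set of representatives is an antichain. Let $G_0$ be the kernel of
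the action of $G$ on $\Omega$. Fix a vertex $x$, and for $\sigma\in\Omega$ and
$g\in G_0$ define
\[
\beta_\sigma(g)=\sum_{\hk\in\sigma}\bigl(\one_\hk(gx)-\one_\hk(x)\bigr).
\]
The sum is finite, and $\beta_\sigma\colon G_0\to\Z$ is a homomorphism because
$G_0$ preserves $\sigma$. By Lemma \ref{Types}(3), all members of $\sigma$ have
the same type for $g$. By Lemma \ref{Types}(5), $\beta_\sigma(g)=0$ exactly
when this type is periodic. Thus $N=\bigcap_\sigma\ker\beta_\sigma$ consists of
the elements of $G_0$ for which every essential halfspace is periodic. It is
normal in $G$, and $G_0/N$ embeds in $\Z^\Omega$.

We claim that $Nx$ is bounded. Let $\hk\in\sigma$ and $K=\ker\beta_\sigma$. The
orbit $K\hk$ is an antichain, so it is finite. Since $\hk$ is attracting for
some element of $G$, and hence for a power lying in $G_0$, the quotient $G_0/K$
is infinite cyclic. Let $c\in G_0$ represent a generator. Then $G_0\hk$ is the
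union of the finite $N$-invariant sets $c^nK\hk$, $n\in\Z$. The members of
$K\hk$ are all attracting or all repelling for $c$. So, for all but finitely
many $n$, the vertex $x$ lies in all members of $c^nK\hk$ or in none, and in
that case no member of $c^nK\hk$ separates two points of $Nx$. Hence only
finitely many members of $G_0\hk$ separate two points of $Nx$. The claim now
follows from Proposition \ref{Short}(2), as $G_0$ has finite index.

The fixed set $Y$ of $N$ is thus a nonempty, closed, convex, $G$-invariant
subset of $X$. The group $G/N$ acts on $Y$ by semisimple isometries
\cite[II.6.2]{BH}. The action is proper, because $|\beta_\sigma(g)|$ is at most
the combinatorial distance from $x$ to $gx$. By the Flat Torus Theorem
\cite[II.7.2]{BH}, a finitely generated virtually abelian group acting properly
by semisimple isometries on a complete CAT(0) space stabilizes a flat.
\end{proof}

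\section{Halfspace patterns that yield free semigroups and free groups}

The first pattern is the ping-pong triple of \cite{KS}.

\begin{lemma}\label{Triple}
If $g_1\hk$ and $g_2\hk$ are disjoint and contained in $\hk$, then $g_1$ and
$g_2$ freely generate a free semigroup.
\end{lemma}

\begin{proof}
Given two distinct positive words, cancel their longest common prefix. If both
remainders are nonempty, they carry $\hk$ to disjoint sets. If one is empty,
the other carries $\hk$ to a proper subset of itself.
\end{proof}

The following is a form of the ``all or nothing'' lemma of \cite{KS} that holds
in any dimension; compare \cite{J}.

\begin{lemma}[All or nothing]\label{AllOrNothing}
Suppose that $\hk$ is attracting for $a$, and that $g\hk$ is comparable with
$\hk$ but is not attracting for $a$. Then $g$ and $a^mg$ freely generate a free
semigroup for some $m$ with $0<|m|\le d^2$.
\end{lemma}

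\begin{proof}
Replacing $(\hk,a)$ by $(\hk^*,a^{-1})$ if necessary, assume that
$g\hk\subset\hk$. By Lemma \ref{Types}, $g\hk$ is wandering for $a$, and
$a^j\hk\subset\hk$ for some $1\le j\le d$. The $d+1$ halfspaces $a^{ij}g\hk$,
$0\le i\le d$, are pairwise incomparable. They lie in $\hk$, so no two are
co-disjoint, and hence two are disjoint. After translating, $g\hk$ is disjoint
from $a^{ij}g\hk$ for some $1\le i\le d$. Apply Lemma \ref{Triple}.
\end{proof}

\begin{definition}
A halfspace $\hk$ is \emph{$R$-small} if $\hk$, $u\hk$ and $v\hk$ are pairwise
disjoint for some $u,v$ of length at most $R$. It is \emph{$R$-large} if
$\hk^*$ is $R$-small.
\end{definition}

\begin{observation}\label{Small}
\leavevmode
\begin{enumerate}
\item A halfspace contained in an $R$-small halfspace is $R$-small.
\item If $\hk$ is $R$-small, then $g\hk$ is $(R+2|g|)$-small.
\item Each vertex lies in only finitely many $R$-small halfspaces.
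\item If $\hk$ is wandering for $g$, then $\hk$ is $r|g|$-small or
$r|g|$-large.
\end{enumerate}
\end{observation}

The first two statements are immediate. For (3), an $R$-small halfspace
containing $x$ separates $x$ from $u^{-1}x$ for some $u$ with $|u|\le R$.
Statement (4) follows from Lemma \ref{Types}(4).

\begin{lemma}\label{Schottky}
If some halfspace is both $R$-small and $R'$-large, then two elements of length
at most $R+R'$ freely generate a free group.
\end{lemma}

\begin{proof}
Let $u,v$ witness that $\hk$ is $R$-small, and let $u',v'$ witness that $\hk^*$
is $R'$-small. The halfspaces $u\hk,v\hk\subset\hk^*$ and
$u'\hk^*,v'\hk^*\subset\hk$ are pairwise disjoint. The element $u(u')^{-1}$
carries the complement of $u'\hk^*$ onto $u\hk$, and $v(v')^{-1}$ carries the
complement of $v'\hk^*$ onto $v\hk$. The classical ping-pong lemma applies.
\end{proof}

\section{Main argument}

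Call a halfspace $\hk$ \emph{narrow} if $\cB(\hk,2d)$ has width at most $2d$.
We begin with a criterion for narrowness.

\begin{lemma}\label{Bipartite}
Suppose that $\hk$ is attracting for $a$, and that no member of $\cB(\hk,2R)$
is wandering for $a$. Then $\cB(\hk,R)$ has width at most $2d$.
\end{lemma}

\begin{proof}
Let $\cA\subset\cB(\hk,R)$ be an antichain. Make it into a graph by joining two
members when they are not transverse. Fix $g\hk\in\cA$ with $|g|\le R$, and put
$b=gag^{-1}$. Then $g\hk$ is attracting for $b$. No member of $\cA$ is
wandering for $b$, because $g^{-1}\cA\subset\cB(\hk,2R)$. If $\hl$ and $\hl'$
are joined, then $\hl'$ is comparable with $\hl^*$, so $\hl'$ and $\hl^*$ have
the same type for $b$ by Lemma \ref{Types}(3). The attracting and repelling
types therefore alternate along every path starting at $g\hk$, and the
component of $g\hk$ is bipartite.

Since $g\hk$ was arbitrary, the whole graph is bipartite. So $\cA$ is a union
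of two families of pairwise transverse halfspaces, and $|\cA|\le2d$.
\end{proof}

The next two propositions are proved under the following assumption.
\begin{equation}\tag{$*$}
\text{No two elements of length at most $10d^3$ freely generate a free
semigroup.}
\end{equation}

\begin{proposition}[Narrow halfspaces exist]\label{Start}
Assume $(*)$. Then every orbit in $\cE$ contains a narrow halfspace.
\end{proposition}

\begin{proof}
Take $\hh$ in the given orbit and $a$ as in Proposition \ref{Short}(1), and put
$\hh_n=a^n\hh$. Suppose that no $\hh_n$ is narrow. By Lemma \ref{Bipartite},
for each $n$ there is $g_n$ with $|g_n|\le4d$ such that $g_n\hh_n$ is wandering
for $a$. By Observation \ref{Small}(4) and (2), each $\hh_n$ is $R$-small or
$R$-large, where
\[
R=2dr+8d=d^3+3d^2+8d.
\]
The $\hh_n$ with $n\le0$ have a common vertex, so by Observation \ref{Small}(3)
only finitely many of them are $R$-small. Likewise only finitely many $\hh_n$
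with $n\ge0$ are $R$-large. So there is a greatest $n$ for which $\hh_n$ is
$R$-large. Then $\hh_{n+1}$ is $R$-small, and $\hh_n=a^{-1}\hh_{n+1}$ is
$(R+4d)$-small. Lemma \ref{Schottky} gives a free group on two generators of
length at most
\[
2R+4d=2d^3+6d^2+20d\le10d^3,
\]
contrary to $(*)$.
\end{proof}

\begin{proposition}[Narrowness spreads]\label{Spread}
Assume $(*)$, and let $\hk$ be essential and narrow. Then $\hk$ is attracting
for an element of length at most $4d$, and $s\hk$ is narrow for every
$s\in F^{\pm1}$.
\end{proposition}

\begin{proof}
The orbit of $\hk$ is infinite, so its Schreier graph contains a simple path
with $2d+1$ vertices starting at $\hk$. Two of these vertices are comparable.
They have the form $t\hk$ and $ut\hk$ with $|t|+|u|\le2d$. For one choice of
sign, $a=t^{-1}u^{\pm1}t$ satisfies $a\hk\subsetneq\hk$. We have $|a|\le4d$,
which proves the first assertion. Moreover,
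\begin{equation}\label{Powers}
|a^m|\le2|t|+d^2|u|\le2d^3\qquad\text{whenever }|m|\le d^2.
\end{equation}

Consider the antichains that contain $\hk$ and span a connected subgraph of the
Schreier graph. Each has at most $2d$ members. Indeed, a larger one would
contain such an antichain with exactly $2d+1$ members, and that would lie in
$\cB(\hk,2d)$. Let $\cT$ be a maximal one. Any two members of $\cT$ are at
distance at most $2d-1$ in the Schreier graph. By maximality, for $\hl\in\cT$
and $s\in F^{\pm1}$, the halfspace $s\hl$ is comparable with a member of $\cT$.
For each $\hl\in\cT$, choose $v$ with $v\hk=\hl$ and $|v|\le2d-1$, and put
$a_\hl=vav^{-1}$. Then $\hl$ is attracting for $a_\hl$.

Let $n=2d^3+4d+2$. We claim that every member of $\cB(\hk,n)$ is attracting for
one of the elements $a_\hl$. Let $g=s_p\cdots s_1$ with $s_i\in F^{\pm1}$ and
$p\le n$. Put $\hl_0=\hk$, and inductively choose $\hl_i\in\cT$ comparable with
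$s_i\hl_{i-1}$. Write $\hl=\hl_p$ and
\[
\hh_i=s_p\cdots s_{i+1}\hl_i\qquad(0\le i\le p),
\]
so that $\hh_0=g\hk$ and $\hh_p=\hl$. The halfspaces $\hh_{i-1}$ and $\hh_i$
are comparable, and $\hh_{i-1}=c_i\hh_i$ for some $c_i$ with
\[
|c_i|\le2(p-i)+1+(2d-1)\le2n+2d-2.
\]
Suppose that $\hh_i$ is attracting for $a_\hl$ and $\hh_{i-1}$ is not. By Lemma
\ref{AllOrNothing}, $c_i$ and $a_\hl^mc_i$ freely generate a free semigroup for
some $|m|\le d^2$. By \eqref{Powers}, their lengths are at most
\[
2d^3+2(2d-1)+(2n+2d-2)=6d^3+14d\le10d^3,
\]
contrary to $(*)$. Since $\hh_p$ is attracting for $a_\hl$, so is $\hh_0$, and
the claim is proved.

By the claim and Lemma \ref{Types}(2), the width of $\cB(\hk,n)$ is at most
$d\,|\cT|\le2d^2$. If some $\hk'\in\cB(\hk,4d+2)$ were wandering for $a$, then
by \eqref{Powers} the halfspaces $a^m\hk'$ with $|m|\le d^2$ would form an
antichain of size $2d^2+1$ in $\cB(\hk,n)$. So there is no such $\hk'$, and
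Lemma \ref{Bipartite} shows that $\cB(\hk,2d+1)$ has width at most $2d$. This
ball contains $\cB(s\hk,2d)$ for every $s\in F^{\pm1}$.
\end{proof}

The main theorem follows by combining these two propositions.

\begin{theorem*}
Either two words of length at most $10d^3$ in $F$ freely generate a free
semigroup, or $G$ stabilizes a flat and has a normal subgroup $N$ that fixes a
point, with $G/N$ virtually abelian.
\end{theorem*}

\begin{proof}
Assume $(*)$. Schreier graphs are connected, so Propositions \ref{Start} and
\ref{Spread} show that every essential halfspace is narrow, and hence is
attracting for an element of length at most $4d$. There are finitely many such
elements. By Lemma \ref{Types}(2), $\cE$ is a finite union of sets of width at
most $d$, so it has finite width. Apply Proposition \ref{Flat}.
\end{proof}

To deduce Corollary \ref{Growth}, note that $N$ is finite when point
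stabilizers are finite, and that a finitely generated finite-by-(virtually
abelian) group is virtually abelian. So if $G$ is not virtually abelian, the
first alternative holds for every finite generating set.

\section{From free semigroups to free groups}

We now prove Theorem \ref{Tits}. If there is no short free subgroup, the
homomorphisms $\beta_\sigma$ of Proposition \ref{Flat} can still be defined on
short words, and they will force a free semigroup to produce a large point
stabilizer. Let $\Phi$ be the free group on $F$, acting on $X$ through $G$. For
a finite set $\Omega$, let $\Sym(\Omega)$ act on $\Z^\Omega$ by
$(\tau f)_\sigma=f_{\tau^{-1}\sigma}$.

\begin{proposition}\label{Local}
Let $M\ge d$ be an integer and put $R=13d^2M$. Suppose that no halfspace is
both $R$-small and $R$-large. Then there are a set $\Omega$ with
$|\Omega|\le2d+1$ and a homomorphism
$\pi\colon\Phi\to\Z^\Omega\rtimes\Sym(\Omega)$ such that no word of length at
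most $M$ in $\ker\pi$ has an attracting halfspace.
\end{proposition}

\begin{proof}
Let $\cC(\rho)$ be the set of halfspaces that are neither $\rho$-small nor
$\rho$-large. These sets decrease as $\rho$ increases, and are closed under
complementation. By Observation \ref{Small}, we have
$g\,\cC(\rho+2|g|)\subset\cC(\rho)$, and a halfspace nested between two members
of $\cC(\rho)$ belongs to $\cC(\rho)$.

\smallskip\noindent\emph{Step 1: the set $\Omega$.}
Write $\hk\sim_n\hl$ if $\hk$ and $\hl$ have the same type for every element of
length at most $n$. Suppose that $rn\le\rho$. Then no member of $\cC(\rho)$ is
wandering for such an element. By Lemma \ref{Types}(3), if
$\hk,\hl\in\cC(\rho)$ are not transverse, then $\hl\sim_n\hk$ or
$\hl\sim_n\hk^*$. So $\cC(\rho)$ meets at most $d$ complementary pairs of
classes, and in particular at most $2d+1$ classes.

Put $\rho_0=11d^2M$. For $0\le i\le2d+2$ we have
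\[
r(M+2i)\le\tfrac54d^2\cdot7M\le\rho_0-2i.
\]
In this range, the number of $\sim_{M+2i}$-classes meeting $\cC(\rho_0-2i)$ is
nondecreasing in $i$ and is at most $2d+1$. Two consecutive values are
therefore equal. This gives $n\ge M$ and $\rho\le\rho_0$ such that $\sim_n$ and
$\sim_{n+2}$ agree on $\cC(\rho-2)$, and every class in $\cC(\rho-2)$ meets
$\cC(\rho)$. Let $\Omega$ be the set of these classes, regarded as subsets of
$\cC(\rho-2)$, and write $[\hk]$ for the class of $\hk$.

For $s\in F^{\pm1}$ and $\hk\in\cC(\rho)$, put $s[\hk]=[s\hk]$. This is well
defined, because $\hk\sim_{n+2}\hl$ implies $s\hk\sim_ns\hl$. If
$\hl\in\cC(\rho)$ and $[\hl]=[s\hk]$, then $\hl\sim_{n+2}s\hk$, so
$[s^{-1}\hl]=[\hk]$. Hence $s$ and $s^{-1}$ define inverse permutations. We
obtain an action of $\Phi$ on $\Omega$ with
\begin{equation}\label{Equivariant}
[w\hk]=w[\hk]\qquad\text{whenever }|w|\le M\text{ and }\hk\in\cC(\rho_0+2M).
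\end{equation}
Note that $R-2dM\ge\rho_0+2M$.

\smallskip\noindent\emph{Step 2: a base vertex.}
Using Observation \ref{Small}(3), choose a vertex $y$ lying in as few $R$-small
halfspaces as possible. We claim that it lies in none. Otherwise let $\hk$ be
minimal among them. By Observation \ref{Small}(1), $\hk$ is minimal among all
halfspaces containing $y$, so we may move $y$ across the hyperplane of $\hk$
alone. Since $\hk^*$ is not $R$-small, this lowers the count, a contradiction.

If $|g|\le M$ and $\hk$ separates $y$ from $gy$, then each of $\hk$ and $\hk^*$
contains $y$ or $gy$. By Observation \ref{Small}(2), it follows that
$\hk\in\cC(R-2M)$.

\smallskip\noindent\emph{Step 3: the homomorphism.}
For $\sigma\in\Omega$ and $w\in\Phi$, put
\[
\beta_\sigma(w)=\sum_{\hk\in\sigma}\bigl(\one_\hk(wy)-\one_\hk(y)\bigr).
\]
Let $w=s_1\cdots s_p$ with $s_i\in F^{\pm1}$ and $p\le M$, and put
$w_i=s_1\cdots s_i$. The halfspaces separating $w_{i-1}y$ from $w_iy$ are the
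$w_{i-1}\hk$ with $\hk$ separating $y$ from $s_iy$. By Step 2,
\eqref{Equivariant} applies to these $\hk$. Telescoping gives
\begin{equation}\label{Cocycle}
\beta_\sigma(w)=\sum_{i=1}^p\beta_{w_{i-1}^{-1}\sigma}(s_i).
\end{equation}
Define $\pi$ on $s\in F$ by $\pi(s)=(\beta(s),s)$, where
$\beta=(\beta_\sigma)_{\sigma\in\Omega}$ and the second coordinate is the
permutation induced by $s$. Applied to the word $ss^{-1}$, equation
\eqref{Cocycle} shows that the same formula holds for $s^{-1}$. It then shows
that $\pi(w)=(\beta(w),w)$ for every word $w$ of length at most $M$.

\smallskip\noindent\emph{Step 4: the kernel.}
Let $w\in\ker\pi$ have length at most $M$, and suppose that $\hk$ is attracting
for $w$. The set $I$ of integers $i$ such that $w^i\hk$ separates $y$ from $wy$
is finite, and it is nonempty by Lemma \ref{Types}(5). Let $i_0$ and $i_1$ be
its least and greatest elements. By Lemma \ref{Types}(2), for each
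$i_0\le i\le i_1$ there are $0\le e,e'<d$ with
\[
w^{i_1-e'}\hk\subset w^i\hk\subset w^{i_0+e}\hk.
\]
By Step 2 the outer two halfspaces lie in $\cC(R-2dM)$, and so $w^i\hk$ does as
well. As $w$ acts trivially on $\Omega$, \eqref{Equivariant} shows that all the
$w^i\hk$ with $i\in I$ lie in a single class $\sigma$.

Since $n\ge M$, every member of $\sigma$ is attracting for $w$, so the same
argument applies to every $\langle w\rangle$-orbit meeting $\sigma$. By Lemma
\ref{Types}(5), each such orbit contributes $0$ or $1$ to $\beta_\sigma(w)$,
and the orbit of $\hk$ contributes $1$. This contradicts $\beta(w)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tits}]
Suppose that $G$ is not virtually abelian. As in the proof of Corollary
\ref{Growth}, there are $a,b\in G$ of length at most $10d^3$ that freely
generate a free semigroup. We now work in $\langle a,b\rangle$ and measure
lengths with respect to $\{a,b\}$. Put $q=2d+1$, and let $m$ be the least
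positive integer with
\[
2^m>B\,q!\,(m+1)^{2q^2}.
\]
Then $m\le C_1(d^3+\log B)$ for an absolute constant $C_1$. Put $M=4dm$ and
$R=13d^2M=52d^3m$.

Suppose that no halfspace is both $R$-small and $R$-large, and let $\pi$ be
given by Proposition \ref{Local}. If $w$ is a positive word of length $m$ in
$a$ and $b$, then each $\Z$-coordinate of $\pi(w)$ is a sum of $m$ terms taken
from the at most $2q$ coordinates of $\pi(a)$ and $\pi(b)$. So these $2^m$
words have at most $q!\,(m+1)^{2q^2}$ images under $\pi$, and some $B+1$ of
them, say $w_0,\dots,w_B$, have the same image. They represent distinct
elements of $G$. Hence the subgroup $K$ generated by the elements
$w_0^{-1}w_i$ has more than $B$ elements.

A word of length at most $2d$ in these generators of $K$ lies in $\ker\pi$ and
has length at most $M$ in $a$ and $b$. It therefore has no attracting
halfspace. By Proposition \ref{Short}, $K$ fixes a point, which contradicts the
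bound on stabilizers.

So some halfspace is both $R$-small and $R$-large. Lemma \ref{Schottky} gives a
free group on two generators of length at most $2R$ in $a$ and $b$, and thus of
length at most $1040\,d^6m$ in $F$.
\end{proof}

\section{Examples}\label{Examples}

Grigorchuk and de la Harpe \cite{GH} found groups, commensurable with products
of nonabelian free groups, whose growth rates tend to $1$. The following
example has the same feature, with a simple estimate in terms of the dimension.

\begin{example}[Dependence on the dimension]\label{Wreath}
Let $A=\langle\alpha\rangle*\langle\gamma\rangle=\Z/2*\Z/3$, with Bass--Serre
tree $T$. The group $G_d=A^d\rtimes\Sym(d)$ acts properly and cocompactly on
$T^d$, and stabilizes no flat. Let $F$ consist of $\alpha$ in the first
coordinate, $\gamma$ in the last coordinate, and the $d-1$ adjacent
transpositions. Every proper subset of $F$ generates a finite group, so every
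word of length at most $d$ has finite order. Thus neither $10d^3$ in Theorem
\ref{Main} nor $2d$ in Proposition \ref{Short} can be lowered below $d+1$.

Now read a word of length $n$ as $d$ strands, which cross at the
transpositions and collect the letters $\alpha^{\pm1}$ and $\gamma^{\pm1}$ at
the two extreme positions. Between collecting letters of different kinds, a
strand takes part in at least $d-1$ crossings. Each crossing involves two
strands, so the $d$ coordinates of the resulting element have total syllable
length at most $d+2n/(d-1)$. There are at most $3\cdot2^{\ell/2}$ elements of
syllable length $\ell$ in $A$. Hence
\[
\omega(G_d,F)\le2^{1/(d-1)}.
\]
\end{example}

\begin{example}[Free actions]
Keep the notation of Example \ref{Wreath}, and let $\Phi$ be the free group on
$F$. Let $K\le\Phi$ be the preimage of a torsion-free normal subgroup of finite
index in $G_d$, and put $Q=\Phi/[K,K]$. We recall why $Q$ is torsion-free. If
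$g^n\in[K,K]$ with $n\ge1$, then $L=\langle g,K\rangle$ is free and $L/K$ is
cyclic, so $g\in[L,L]\subset K$. Since $K/[K,K]$ is torsion-free, $g\in[K,K]$.

The group $Q$ embeds in the wreath product of $K/[K,K]$ with the finite group
$\Phi/K$, so it acts properly on a cubulated Euclidean space $E$. Let
$\widetilde G_d$ be the image of $\Phi$ in $G_d\times Q$. An element of finite
order in $\widetilde G_d$ is trivial in $Q$, so it comes from $K$ and is
trivial in $G_d$ as well. Thus $\widetilde G_d$ is torsion-free and acts freely
on $T^d\times E$. It is not virtually abelian, and since $Q$ has polynomial
growth, $\omega(\widetilde G_d)\le2^{1/(d-1)}$. So even for free actions, no
lower bound greater than $1$ holds in all dimensions at once.
\end{example}

\begin{example}[Dependence on the stabilizers]
For $M\ge1$, consider the usual truncation of the lamplighter presentation,
\[
H_M=\langle a,t\mid a^2,\ [a,t^iat^{-i}]\ \ (1\le i\le M)\rangle .
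\]
This is a non-ascending HNN extension of $(\Z/2)^{M+1}$. It contains a
nonabelian free group, and it acts on a tree with stabilizers of order at most
$B=2^{M+1}$ and with no invariant point or line. If $u$ and $v$ have length at
most $M/4$, then $[u,v]$ and $[u^{-1},v]$ are products of conjugates
$t^iat^{-i}$ with $|i|\le M/2$, so they commute. Hence $u$ and $v$ do not
freely generate a free group. This shows that the term $\log B$ in Theorem
\ref{Tits} has the right order for fixed $d$, and that Theorem \ref{Main} fails
with free groups in place of free semigroups.
\end{example}

\end{document}
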